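\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\condR}{$(\mf R)$}
\newcommand{\condM}{$(\mf M)$}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diag}{diag}

\title[Rigidity of Higher-Rank Translation Actions]{On the Rigidity of Higher-Rank Translation Actions under $C^1$ Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an abelian action by translations on a compact quotient of a semisimple Lie group of noncompact type is $C^{\infty,1,\infty}$ locally rigid as soon as it has no rank one factor. The action need not be generic, semisimple or accessible. In place of cycle groups and central extensions we use averages over perturbed unstable leaves, which we prove to converge exponentially fast.
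\end{abstract}

\maketitle

\section{Introduction}

This paper solves the local rigidity problem, in the $C^1$ topology, for higher-rank partially hyperbolic translation actions on compact quotients of semisimple groups. Let $A=\Z^{d_1}\times\R^{d_2}$, let $\Gamma$ be a cocompact lattice in a connected Lie group $G$, and put $M=G/\Gamma$. A continuous homomorphism $\rho:A\to G$ defines the {\it translation action}
\[ \alpha_\rho^a(x)=\rho(a)x. \]
It is {\it $C^{\infty,r,\infty}$ locally rigid} if every $C^\infty$ action which is close enough to it in the $C^r$ topology, uniformly on a compact generating set of $A$, is $C^\infty$ conjugate to $\alpha_\iota$ for some $\iota$ close to $\rho$.

Let $G$ be semisimple, with finite center and no compact factors. Write the hyperbolic part of $\rho(a)$, in the real Jordan decomposition, as $e^{\ell(a)}$. Then $\ell$ is a homomorphism, and its image spans an abelian $\R$-diagonalizable subalgebra $\mf a$ of $\mf g=\Lie(G)$. The centralizer $N$ of $\mf a$ contains $\rho(A)$, and
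\[ \mf g=\mf n\oplus\bigoplus_\chi \mf g_\chi, \]
where $\mf n=\Lie(N)$ and the {\it roots} $\chi$ are the nonzero weights of $\mf a$. When $\rho=e^\ell$, the action is a {\it restriction of a Weyl chamber flow}. A finite cover of $M$ is a product of quotients $G^i/\Gamma^i$ by irreducible lattices. We say that there is {\it no rank one factor} if:

\begin{itemize}
\item[\condR] The projection of $\mf a$ to each $\Lie(G^i)$ has dimension at least two.
\end{itemize}

\noindent For irreducible $\Gamma$, this is just the condition $\dim\mf a\ge2$.

\begin{theorem}[The Main Theorem]\label{main}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, let $\Gamma$ be a cocompact lattice, and let $\rho:A\to G$ satisfy \condR. For every $C^\infty$ action $\alpha$ sufficiently $C^1$-close to $\alpha_\rho$, there are a homomorphism $\iota:A\to N$ and a $C^\infty$ diffeomorphism $h$ of $M$ with
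\[ h\circ\alpha^a=\alpha_\iota^a\circ h\qquad(a\in A). \]
As $\alpha$ tends to $\alpha_\rho$, $\iota$ tends to $\rho$ and $h$ tends uniformly to the identity.
\end{theorem}

For restrictions of Weyl chamber flows the hypothesis cannot be weakened.

\begin{corollary}\label{sharp}
With $G$ and $\Gamma$ as above, a restriction of a Weyl chamber flow is $C^{\infty,1,\infty}$ locally rigid if and only if it satisfies \condR.
\end{corollary}

The earlier results are as follows.

\begin{enumerate}[(i)]
\item Katok and Spatzier treated the Anosov Weyl chamber flows \cite{ks97}.
\item Damjanovi\'c and Katok introduced the geometric method for generic restrictions on special linear groups \cite{dk11}. Further groups were handled in \cite{dam,w10}.
\item Vinhage proved $C^{\infty,1,\infty}$ rigidity of generic restrictions when every simple factor has real rank at least two \cite{v15}.
\item Vinhage and Z.~J.~Wang obtained a H\"older conjugacy for $C^1$-small perturbations when $\mf a$ projects to every {\it simple} factor with dimension at least two. They proved it smooth when no root of a maximal split Cartan subalgebra containing $\mf a$ vanishes on $\mf a$ \cite{vw}.
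\item Vinhage proved cocycle rigidity for certain generic restrictions which have rank one in some simple factors \cite{v16}.
\item By a KAM scheme, Z.~J.~Wang proved $C^{\infty,r_0,\infty}$ rigidity, for some $r_0$, when $\Gamma$ is irreducible and $\dim\mf a\ge2$ \cite{wkam}.
\end{enumerate}

Theorem \ref{main} shows that on $G/\Gamma$ one can take $r_0=1$ in (vi). It goes beyond (iv) in three situations. The first is that $\mf a$ is singular, as is the plane $\diag(t,t,s,-2t-s)$ in $\mf{sl}(4,\R)$. Here Jordan blocks occur, and the conjugacy was only known to be H\"older. The second is that $\mf a$ has rank one in some simple factor, as does a plane of diagonal elements for $SL(2,\R)^3$. The third is that $\mf a$ lies in a proper ideal, so that the action is not accessible. In the last two situations we know of no general earlier result giving even a topological conjugacy for $C^1$-small perturbations.

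Semisimplicity enters the proof only through mixing. Call a connected Lie group {\it almost algebraic} if it has a representation $\pi$ with finite kernel whose image is the identity component of a real algebraic group. The definitions of $\ell$, $\mf a$, $N$ and the roots make sense for such a group. Call $\eta\in\mf a$ {\it almost regular} if the roots vanishing at $\eta$ are pairwise proportional, and consider the condition:

\begin{itemize}
\item[\condM] There are two non-proportional roots, and for every almost regular $\eta$ there are $C,\kappa,r>0$ such that, for $s\ge0$ and normalized Haar measure on $M$,
\[ \Big|\int \varphi_1(e^{s\eta}y)\varphi_2(y)\,dy-\int\varphi_1\int\varphi_2\Big|\le Ce^{-\kappa s}\|\varphi_1\|_{C^r}\|\varphi_2\|_{C^r}. \]
\end{itemize}

\begin{theorem}\label{general}
Let $G$ be almost algebraic and $\Gamma$ a cocompact lattice. If $\rho$ and all homomorphisms close to it satisfy \condM, then the conclusion of Theorem \ref{main} holds.
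\end{theorem}

As in \cite{dk11,v15}, we let unipotent subgroups act through the holonomies of the perturbation. Those papers go on to study the relations among the holonomies. We instead average along their orbits and prove that the averages converge exponentially. The limit yields the conjugacy, and the rate yields its smoothness.

Several other ideas are borrowed. The use of singular elements comes from \cite{ks97}, and that of exponential mixing to overcome slow growth of derivatives from \cite{fks,rhw}. The convergence of averages in the presence of slow growth is modeled on Lafforgue's strong property (T) \cite{laf}, as used in \cite{bfh}, although our groups need not have property (T). The central estimate, Proposition \ref{key}, is in the spirit of the multiplicity argument of \cite{sx} and the van der Corput argument of \cite{ven}.

\subsection{Structure of the Paper}
Section \ref{frames-sec} builds a space on which the holonomies act. In Section \ref{singular-sec} we show that averages along the unstable group of a singular element are almost invariant under the root groups commuting with that element. Section \ref{wall-sec} spreads this invariance to all root groups and deduces convergence. Section \ref{conj-sec} constructs a conjugacy of any prescribed finite smoothness. The results above are proved in Section \ref{proof-sec}, and Section \ref{comments-sec} lists the cases we do not treat.

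\section{Lyapunov Foliations and Their Frames}\label{frames-sec}

In Sections \ref{frames-sec}--\ref{conj-sec}, $G$ is almost algebraic and $\rho$ satisfies \condM. Give $G$ a right-invariant Riemannian metric and write $|g|=d(e,g)$. Add $\Ad$ as a summand to $\pi:G\to GL(E)$ and put $\|g\|=\max(\|\pi(g)\|,\|\pi(g)^{-1}\|)$, so that $|g^{-1}cg|\le\|g\|\,|c|$. Constants $C$ depend only on $G,\Gamma,\rho$ and on any subscripts shown. In particular they do not depend on higher derivatives of $\alpha$.

The kernels of the roots cut $\mf a$ into {\it Weyl chambers}, whose open faces of codimension one are the {\it walls}. Fix a finite set $\mc E=-\mc E$ with one point in each chamber and each wall. Its points are almost regular. Let $\lambda$ be the least positive value of a root on $\mc E$. For $\eta\in\mc E$ put
\[ V_\eta=\exp\bigoplus_{\chi(\eta)>0}\mf g_\chi,\qquad L_\eta=N\,Z_G(\eta)^\circ,\qquad Q_\eta=L_\eta V_{-\eta}. \]
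If $\eta$ is in a chamber then $L_\eta=N$. Near the identity $G$ is the product of $Q_\eta$ and $V_\eta$. Conjugation by $e^{s\eta}$, $s\ge0$, enlarges small elements of $Q_\eta$ by at most a bounded factor.

\begin{lemma}\label{minimal}
Each $V_\eta$ acts minimally on $M$.
\end{lemma}

\begin{proof}
Let $S$ be closed, nonempty and $V_\eta$-invariant, and let $\delta>0$. By mixing and compactness, for large $s$ the image under $e^{s\eta}$ of every $\delta$-ball is $\delta$-dense. Center the ball at $y\in e^{-s\eta}S$. Its points have the form $qvy$ with $q\in Q_\eta$, $v\in V_\eta$ of size $O(\delta)$, and $e^{s\eta}qvy$ is within $O(\delta)$ of $S$. Hence $S=M$.
\end{proof}

For $a$ in the generating set, write $\alpha^ax=B(a,x)x$ with $B(a,x)$ close to $\rho(a)$. This lifts $\alpha$ to an action on $G$ commuting with the right action of $\Gamma$: the lifts satisfy the relations of $A$, since a deck transformation close to the identity is trivial. Thus $B$ extends to a cocycle.

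\begin{lemma}\label{section}
There is a continuous $\Gamma$-invariant map $\sigma:G\to N\backslash G$ such that $\Pi(x)=\sigma(x)x$ is $\alpha$-invariant. It depends continuously on $\alpha$, and equals the base point when $\alpha=\alpha_\rho$.
\end{lemma}

\begin{proof}
Choose $b\in A$ with $\ell(b)$ in a chamber. The base point of $N\backslash G$ is a hyperbolic fixed point of right multiplication by $\rho(b)^{-1}$. Right multiplication by any $B(b,x)^{-1}$ is $C^1$-close to this map. So there is exactly one point $\sigma(x)$ such that $\sigma(x)B(jb,x)^{-1}$ stays in a fixed small neighborhood of the base point for all $j\in\Z$, and it is continuous in $(\alpha,x)$. For $a$ in the generating set, $\sigma(\alpha^ax)B(a,x)$ has the same property, because $\alpha^a$ commutes with $\alpha^b$ and $\rho(a)\in N$. Hence it equals $\sigma(x)$.
\end{proof}

Define the space of {\it frames}
\[ \widetilde Z=\{(x,g)\in G\times G:\Pi(x)=Ng\},\qquad Z=\widetilde Z/\Gamma, \]
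where $\Gamma$ acts diagonally on the right. Distances are measured in $G\times G$ and $(G\times G)/\Gamma$. For $z=(x,g)$ put
\[ \omega(z)=gx^{-1},\qquad \|z\|=\|\omega(z)\|,\qquad p(z)=g\Gamma\in M. \]
Let $Z(K)=\{\|z\|\le K\}$, a compact set, and $Z_y(K)=Z(K)\cap p^{-1}(y)$. There are commuting actions of $N$ and $A$, given by $n(x,g)=(x,ng)$ and $\alpha^a(x,g)=(\alpha^ax,g)$.

Fix $a_i\in A$ such that the $\ell(a_i)$ form a basis of $\mf a$. For $\xi=\sum\xi_i\ell(a_i)$, let $[\xi]=\sum k_ia_i$, where $k_i$ is $\xi_i$ rounded toward zero. Put
\[ \Phi_\xi(x,g)=(\alpha^{[\xi]}x,e^\xi g). \]
These maps commute, $\Phi_{-\xi}=\Phi_\xi^{-1}$, and $\Phi_\xi$ covers the {\it unperturbed} translation $e^\xi$ of $M$. The next lemma says that they distort the fibers of $p$ slowly.

\begin{lemma}\label{growth}
There is $\theta\in(0,1]$ such that for every $\ve>0$ the following hold when $\alpha$ is close enough to $\alpha_\rho$.
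\begin{enumerate}[(i)]
\item $\|\Phi_\xi z\|\le C_\ve e^{\ve|\xi|}\|z\|$.
\item If $z$ and $z'=(e^Y,c)z$ lie in $\widetilde Z$, then
\[ d(\Phi_\xi z,\Phi_\xi z')\le C_\ve e^{\ve|\xi|}\Big(|Y|+\|z\|^\theta\big(|c|+|e^\xi ce^{-\xi}|\big)^\theta\Big), \]
provided the right side is at most $1$.
\item If $z\in\widetilde Z$ and $\|z\|\,|c|\le1/C$, there is $(e^Y,c)z\in\widetilde Z$ with $|Y|\le C(\|z\|\,|c|)^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma(x)=NH_0(x)$ with $H_0(x)$ close to $e$. Then $B_0(a,x)=H_0(\alpha^ax)B(a,x)H_0(x)^{-1}$ is a cocycle with values in $N$. If $\omega(z)=nH_0(x)$ and $a=[\xi]$, then
\[ \omega(\Phi_\xi z)=n\,e^\xi B_0(a,x)^{-1}H_0(\alpha^ax), \]
as $e^\xi$ is central in $N$. The commuting matrices $\pi(e^{-\ell(a_i)}\rho(a_i))^{\pm1}$ have eigenvalues of modulus one, so they have norm at most $e^\ve$ in a suitable norm. Since $e^{-\ell(a)}B_0(a,x)$ is a product of $O(1+|\xi|)$ elements close to these, (i) follows after renaming $\ve$.

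Replace the element $b$ above by a large multiple, and fix a small $r_0>0$. Let $x'=e^Yx$ with $|Y|\le r_0$, and split $Y=Y_-+Y_0+Y_+$ according to the signs of the weights on $\ell(b)$. For $a\in\{\pm b,\pm a_i\}$ we have $\alpha^ax'=e^{Y'}\alpha^ax$ with
\begin{equation}\label{step}
|Y'-\Ad\rho(a)Y|\le\ve_1|Y|,
\end{equation}
where $\ve_1\to0$ as $\alpha\to\alpha_\rho$ in $C^1$. Let $\delta$ be the distance from $\sigma(x)$ to $\sigma(x')e^Y$ in a fixed Riemannian metric on $N\backslash G$. We claim that $|Y|\le C(|Y_0|+\delta^\theta)$.

This is clear if $Y_0$ is the largest component, so by symmetry suppose that $Y_+$ is. By \eqref{step}, under each iterate of $\alpha^b$ it remains the largest and at least doubles, as long as $|Y|\le r_0$. After $O(\log(1/|Y|))$ iterates, $|Y|$ is comparable to $r_0$. At that time $\delta\ge1/C$, because $\sigma$ is close to the base point. Each iterate multiplies both points defining $\delta$ on the right by the same element $B(b,\cdot)^{-1}$, and so changes $\delta$ by a bounded factor. Hence initially $\delta\ge|Y|^C/C$, which is the claim.

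If $z=(x,g)$ and $(x',cg)$ lie in $\widetilde Z$, then $\sigma(x')e^Y=\sigma(x)\,\omega(z)^{-1}c\,\omega(z)$. Thus
\begin{equation}\label{cone}
|Y|\le C\big(|Y_0|+(\|z\|\,|c|)^\theta\big).
\end{equation}

For (iii), consider $Y\mapsto\sigma(e^Yx)e^Y$ on the $r_0$-ball of $\bigoplus\mf g_\chi$. It is uniformly close to the chart $Y\mapsto Ne^Y$. By Brouwer's theorem its image contains a fixed neighborhood of the base point, and hence $\sigma(x)\omega(z)^{-1}c\,\omega(z)$. This gives a point $(e^Y,c)z\in\widetilde Z$ with $Y_0=0$, and \eqref{cone} bounds $Y$.

For (ii), follow the pair $\Phi_{t\xi}z,\Phi_{t\xi}z'$ for $0\le t\le1$. Its second coordinates differ by $c_t=e^{t\xi}ce^{-t\xi}$. In an eigenbasis for $\mf a$, each entry of $\pi(c_t)-I$ is monotone in absolute value, so $|c_t|\le C(|c_0|+|c_1|)$. The first coordinates undergo $O(1+|\xi|)$ steps $\alpha^{\pm a_i}$. Measure $Y_0$ in the adapted norm. By \eqref{step} and \eqref{cone}, when $\ve_1$ is small each step gives
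\[ |Y_0'|\le e^{2\ve}|Y_0|+C_\ve\big(\|\Phi_{t\xi}z\|\,|c_t|\big)^\theta. \]
Iterate, use (i) and \eqref{cone}, and rename $\ve$. The smallness assumption keeps $|Y|\le r_0$ throughout.
\end{proof}

\begin{proposition}\label{action}
For $\alpha$ close to $\alpha_\rho$, each $V_\eta$ acts on $\widetilde Z$, commuting with $\Gamma$, by maps of the form $u(x,g)=(x',ug)$. Moreover:
\begin{enumerate}[(i)]
\item These actions agree on the intersections $V_\eta\cap V_{\eta'}$ and commute with $A$. Also $n(uz)=(nun^{-1})(nz)$ for $n\in N$. In particular $\Phi_\xi u\Phi_{-\xi}$ is the action of $e^\xi ue^{-\xi}$.
\item $d(z,uz)\le C(\|z\|\,|u|)^\theta$ if $\|z\|\,|u|\le1/C$.
\item For every $\ve>0$, $\|uz\|\le C_\ve(\|u\|\,\|z\|)^\ve\|z\|$ if $\alpha$ is close enough to $\alpha_\rho$.
\item $uz$ is continuous in $(\alpha,u,z)$, and $\omega(uz)=\omega(z)$ when $\alpha=\alpha_\rho$.
\end{enumerate}
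\end{proposition}

\begin{proof}
Use Lemma \ref{growth} with $\ve$ much smaller than $\theta\lambda$. Put $z_s=\Phi_{-s\eta}z$ and $u_s=e^{-s\eta}ue^{s\eta}$, so that $|u_s|\le C\|u\|^Ce^{-\lambda s}$. We define $uz$ to be the unique point $z'=(x',ug)\in\widetilde Z$ with
\begin{equation}\label{defining}
d(z_s,\Phi_{-s\eta}z')=O(e^{-\theta\lambda s/2})\qquad(s\to\infty).
\end{equation}
Uniqueness follows from Lemma \ref{growth}(ii) with $c=e$.

For existence, Lemma \ref{growth}(iii) gives, for large integers $s$, a point $w_s=(e^Y,u_s)z_s$ within $C(\|z_s\|\,|u_s|)^\theta$ of $z_s$. The points $w_s$ and $\Phi_{-s\eta}\Phi_{(s+1)\eta}w_{s+1}$ have the same second coordinate, and their distance obeys a bound of the same form. By Lemma \ref{growth}(i) and (ii), the sequence $\Phi_{s\eta}w_s$ is Cauchy and its limit satisfies \eqref{defining}. If $\|z\|\,|u|$ is small we may start at $s=0$, which proves (ii).

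The group law and the commutation rules follow from uniqueness, since elements of $A$ and $N$ act by Lipschitz maps commuting with $\Phi_\xi$. If $u$ also lies in $V_{\eta'}$, these rules and (ii) show that $uz$ satisfies \eqref{defining} for $\eta'$. This proves (i). For (iii), write $uz=\Phi_{s\eta}u_sz_s$ with $s=O(\log(2\|u\|\,\|z\|))$ so large that (ii) applies to $u_sz_s$.

The constants in \eqref{defining} are locally uniform in $(\alpha,u,z)$, so continuity follows from (iii) and uniqueness. For $\alpha_\rho$ we have $u(x,nx)=(n^{-1}unx,unx)$.
\end{proof}

\section{Averages along Singular Directions}\label{singular-sec}

To avoid tracking exponents we argue along sequences. Fix actions $\alpha_j\to\alpha_\rho$ in $C^1$ and numbers $T_j\to\infty$. Points, group elements, functions and measures may depend on $j$. The positive exponents $\beta,\gamma,\delta,\kappa$, the roots, and the elements of $\mc E$ do not. We drop the index, and inequalities are meant for large $j$.

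\begin{itemize}
\item A number is {\it tame} if its absolute value is at most $T^{o(1)}$. It is {\it negligible} if its absolute value is at most $T^{-\kappa}$ for some $\kappa>0$. We write $\approx$ for equality of numbers or points up to a negligible distance.
\item A point $z$ or an element $g\in G$ is tame if $\|z\|$ or $\|g\|$ is. The element $g$ is negligible if $|g|$ is.
\item A signed measure on $Z$ is tame if its total variation is tame and it is supported in $Z(K)$ for a tame $K$.
\item A continuous function $\varphi$ on $Z$ is {\it slow} if it takes tame values at tame points, and $\varphi(z)\approx\varphi(z')$ whenever $z\approx z'$ are tame. For functions, $\varphi_1\approx\varphi_2$ means $\varphi_1(z)\approx\varphi_2(z)$ at all tame points.
\end{itemize}

\begin{lemma}\label{uniform}
Let $X(\alpha,T,w)$ be a number depending on a parameter $w$, to which a size is attached.
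\begin{enumerate}[(i)]
\item Suppose that, along the given sequence, $X$ is negligible for every choice of parameters of tame size. Then for some $\kappa>0$ and all large $j$, we have $|X|\le T^{-\kappa}$ for all $w$ of size at most $T^\kappa$.
\item If the hypothesis holds along every sequence $(\alpha_j,T_j)$, then one $\kappa$ works for all $\alpha$ in a neighborhood of $\alpha_\rho$ and all $T\ge1/\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise choose counterexamples for $\kappa=1,\frac12,\frac13,\dots$, with increasing $j$ in (i) and in shrinking neighborhoods in (ii). They have tame size, and $X$ is not negligible along them.
\end{proof}

In particular, an error which is negligible for every choice of a parameter is negligible uniformly in that parameter. We use this without comment.

\begin{lemma}\label{basic}
There is a constant $D$, depending only on $G$ and $\rho$, with the following properties. Let $z$ be tame, $|\xi|=O(\log T)$, and $u\in V_\eta$ with $\|u\|\le T^{O(1)}$. Let $z'=(e^Y,c)z\in Z$ with $Y$ and $c$ negligible.
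\begin{enumerate}[(i)]
\item $\Phi_\xi z$ and $uz$ are tame. If $u$ is negligible, then $uz\approx z$.
\item If $e^\xi ce^{-\xi}$ is negligible, then $\Phi_\xi z'\approx\Phi_\xi z$.
\item If $\|u\|^D|c|$ is negligible, then $uz'\approx uz$.
\item A point $z'$ as above exists for every negligible $c$.
\item For tame $K$ and $\delta>0$, $Z(K)$ is a union of at most $T^{D\delta}$ compact sets, each of which meets every fiber of $p$ in a set of diameter at most $T^{-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\alpha_j\to\alpha_\rho$, the estimates of Section \ref{frames-sec} eventually hold for every $\ve$. This gives (i), (ii) and (iv).

For (iii), let $e^{\lambda s}=\|u\|^CT^\gamma$, so that $u_s=e^{-s\eta}ue^{s\eta}$ is negligible. If $D$ is large and $\gamma$ is small, $e^{-s\eta}ce^{s\eta}$ is negligible too. Then $u_s\Phi_{-s\eta}z'\approx u_s\Phi_{-s\eta}z$ by (ii) and (i). Now apply $\Phi_{s\eta}$ and use (ii) again, noting that $ucu^{-1}$ is negligible.

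For (v), cover $\{\|g\|\le K\}$ by $(KT^\delta)^{O(1)}$ compact sets of diameter $T^{-\delta}$, and take preimages under $\omega^{-1}:z\mapsto xg^{-1}$.
\end{proof}

Thus slow functions remain slow when composed with tame elements of $V_\eta$. Note also that (iii) applies to two nearby points of the same fiber however large the exponent of $\|u\|$ is. The proofs below rest on this asymmetry: a fiber can be replaced by a net of very few points.

Until the end of this section, fix a root $\chi$, a vector $X\in\mf g_\chi$ of tame length, and a slow function $\varphi$. Put
\[ u_t=\exp(tX),\qquad \varphi'=\varphi\circ u_1-\varphi. \]

\begin{lemma}\label{weighted}
Let $R=T^\gamma$, let $K$ be tame, and let $P$ be a measurable function on $[0,R]$ with $\sup|P|$ tame. Put $\Psi(z)=\frac1R\int_0^RP(t)\varphi'(u_tz)\,dt$. Then
\[ \int_M\sup_{Z_y(K)}|\Psi|\,dy\approx0. \]
\end{lemma}

\begin{proof}
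Choose $\xi\in\mf a$ with $\chi(\xi)=1$. Let $b=e^{-(\log\tau)\xi}u_r$, where $\tau$ is uniform in $[1,1+R^{-1/2}]$ and $r$ is independent and uniform in $[0,R^2]$. It acts on $Z$ through the actions of $N$ and of the group $\{u_t\}$. Let $z$ be tame and put $q(t)=\varphi'(u_tz)$. We have $u_tb=e^{-(\log\tau)\xi}u_{\tau t+r}$, and the first factor moves points negligibly. Hence
\[ \Psi(bz)\approx I(\tau,r):=\frac1R\int_0^RP(t)\,q(\tau t+r)\,dt. \]
By telescoping, the integral of $q$ over any subinterval of $[-2R^2,2R^2]$ is tame. For $t,t'\in[0,R]$, shifting $r$ by $\tau t$ gives
\[ \mathbb E\,q(\tau t+r)q(\tau t'+r)=\mathbb E_r\big[q(r)\,\mathbb E_\tau q(r+\tau(t'-t))\big]+O(T^{o(1)}/R). \]
The inner expectation is at most $T^{o(1)}\min(1,R^{1/2}/|t-t'|)$ in absolute value. Therefore $\mathbb E\,I^2\le T^{o(1)}R^{-1/2}$, and $\mathbb E|\Psi(bz)|\approx0$.

Choose a tame $K'$ with $b^{-1}Z(K)\subset Z(K')$ for all $b$. There is $\kappa$ with $\mathbb E|\Psi(bz)|\le T^{-\kappa}$ on $Z(K')$. Take $\delta<\kappa/D$ and a $T^{-\delta}$-net in $Z_y(K')$ with at most $T^{D\delta}$ points. By Lemma \ref{basic}(iii) with $c=e$, the supremum of $|\Psi\circ b|$ on $Z_y(K')$ is, up to a negligible error, at most its sum over the net. Its expectation is thus negligible, uniformly in $y$. Finally $b$ preserves Haar measure on $M$, so
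\[ \int_M\sup_{Z_y(K)}|\Psi|\,dy\le\int_M\mathbb E\sup_{Z_y(K')}|\Psi\circ b|\,dy\approx0.\qedhere \]
\end{proof}

A {\it density} on $V_\eta$ is a compactly supported Lipschitz probability density $\psi$. Its size is the largest of $\sup\psi$, its Lipschitz constant, and the values $\|v\|$ on its support. Fix a density $\psi_\eta$ for each $\eta$. Let $\nu_s^\psi$ be the image of $\psi\,dv$ under conjugation by $e^{s\eta}$, and define
\[ \mc A_s^\psi\varphi(z)=\int\varphi(vz)\,d\nu_s^\psi(v),\qquad
\mc B_s^\psi\varphi(z)=\mc A_s^\psi\varphi(\Phi_{s\eta}z)=\int\psi(v)\varphi(\Phi_{s\eta}vz)\,dv. \]
If $\psi$ is tame and $s=\beta\log T$, there is $\beta'>0$ such that, in total variation,
\begin{equation}\label{folner}
\|v_*\nu_s^\psi-\nu_s^\psi\|\approx0\qquad\text{for }v\in V_\eta,\ \|v\|\le T^{\beta'}.
\end{equation}

A {\it test measure of type $(\eta,\beta)$} is a measure $m=\int v_*m_0\,d\nu^{\psi_\eta}_{\beta\log T}(v)$, where $m_0$ is a tame positive measure on $Z$ with $p_*m_0\le\vol$. Such an $m$ is tame, satisfies $p_*m\le\vol$, and inherits \eqref{folner}.

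\begin{lemma}\label{detect}
If $w$ is slow and $\int w^2\,dm\approx0$ for every test measure of a given type, then $w\approx0$.
\end{lemma}

\begin{proof}
Let $z$ be tame, and let $\nu$ be the measure on $V_\eta$ defining the type. Choose a tame $K$ such that $v^{-1}z'\in Z(K)$ whenever $d(z,z')\le1$ and $v$ is in the support of $\nu$. There is $\kappa$ with $\int w^2dm\le T^{-\kappa}$ whenever $m_0$ is supported in $Z(K)$. Cover $Z(K)$ by sets $S_i$ as in Lemma \ref{basic}(v), choose Borel sections $s_i:p(S_i)\to S_i$, and let $m_i$ be the test measure with $m_0=(s_i)_*(\vol|_{p(S_i)})$.

Over each $y$ within $T^{-\delta}$ of $p(z)$ there is a point $z_y\approx z$. For $v$ in the support of $\nu$, the point $v^{-1}z_y$ lies in some $S_i$, and then $v\,s_i(v^{-1}y)\approx z$ by Lemma \ref{basic}(iii). Integrating over $y$ and $v$ gives, for a negligible $\epsilon$,
\[ C^{-1}T^{-\delta\dim G}\,(|w(z)|-\epsilon)_+^2\le\sum_i\int w^2\,dm_i\le T^{D\delta-\kappa}. \]
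Take $\delta<\kappa/(D+\dim G)$.
\end{proof}

\begin{lemma}\label{pushslow}
If $\psi$ is a tame density on $V_\eta$ and $s=\beta\log T$, then $\mc B_s^\psi w$ is slow for every slow $w$.
\end{lemma}

\begin{proof}
Tameness follows from Lemma \ref{basic}(i). Let $z'=(e^Y,c)z\approx z$. For tame $v\in V_\eta$, write $vc^{-1}v^{-1}=q^{-1}v_1$ with $q\in Q_\eta$ and $v_1\in V_\eta$ negligible. Put $v'=v_1v$, so that $v'c=qv$. On tame sets the map $v\mapsto v'$ is negligibly $C^1$-close to the identity. Hence $\mc B_s^\psi w(z')\approx\int\psi(v)w(\Phi_{s\eta}v'z')\,dv$. Now $v'z'\approx vz$, and the second coordinates of these points differ by $q$. As $e^{s\eta}qe^{-s\eta}$ is negligible, Lemma \ref{basic}(ii) gives $\Phi_{s\eta}v'z'\approx\Phi_{s\eta}vz$.
\end{proof}

The next proposition is where higher rank is used: the kernel of a root contains an exponentially mixing direction.

\begin{proposition}[Key Estimate]\label{key}
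Let $\eta\in\mc E$ satisfy $\chi(\eta)=0$, let $\psi$ be a tame density on $V_\eta$, and let $s=\beta\log T$. Then $\mc A_s^\psi\varphi'\approx0$.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_{s\eta}$. It commutes with $u_t$. Let $\eta'\in\mc E$ lie in the chamber adjacent to $\eta$ on which $\chi>0$, so that $V_{\eta'}$ contains $V_\eta$ and all $u_t$. Let $m$ be a test measure of type $(\eta',1)$. We first show that for every slow $\zeta$,
\begin{equation}\label{correlation}
\int\zeta\cdot(\varphi'\circ\Phi)\,dm\approx0.
\end{equation}

Let $R=T^\gamma$ with $\gamma$ small, and put
\[ \Xi(z,z')=\frac1R\int_0^R\zeta(u_tz)\varphi'(u_tz')\,dt,\qquad
\Xi_K(y,y')=\sup_{Z_y(K)\times Z_{y'}(K)}|\Xi|. \]
By \eqref{folner}, the integral in \eqref{correlation} is $\approx\int\Xi(z,\Phi z)\,dm$. Since $p_*m\le\vol$, for a suitable tame $K$ this is bounded in absolute value by $\int_M\Xi_K(y,e^{s\eta}y)\,dy$.

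Cover $M$, with bounded overlap, by balls $O_i$ of radius $T^{-D'\gamma}$. Here $D'$ is independent of $\gamma$ and so large that $\|u_t\|^DT^{-D'\gamma}$ is negligible for $0\le t\le R$. By Lemma \ref{basic}(iii) and (iv), the supremum of $\Xi_K$ on $O_i\times O_k$ exceeds the infimum of $\Xi_{2K}$ there by at most a negligible amount. If $\gamma$ is small compared with $\beta$, then \condM\ applied to bump functions gives
\[ \vol(O_i\cap e^{-s\eta}O_k)\le C\vol(O_i)\vol(O_k). \]
Therefore, up to a negligible error,
\[ \int_M\Xi_K(y,e^{s\eta}y)\,dy\le C\iint_{M\times M}\Xi_{2K}(y,y')\,dy\,dy'. \]
Lemma \ref{weighted}, with $P(t)=\zeta(u_tz)$, gives $\kappa$ such that
\[ \int_M\sup_{z'\in Z_{y'}(2K)}|\Xi(z,z')|\,dy'\le T^{-\kappa}\qquad\text{for all }z\in Z(2K). \]
Replacing the supremum over $z\in Z_y(2K)$ by the sum over a $T^{-\delta}$-net, with $\delta<\kappa/D$, shows that the double integral is negligible. This proves \eqref{correlation}.

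The function $w=\mc B_s^\psi\varphi'$ is slow by Lemma \ref{pushslow}, and
\[ \int w^2\,dm=\int\psi(v)\int(w\circ v^{-1})\,(\varphi'\circ\Phi)\,d(v_*m)\,dv. \]
By \eqref{folner} we may replace $v_*m$ by $m$, and then the inner integral is negligible by \eqref{correlation}. Lemma \ref{detect} gives $w\approx0$. Hence $\mc A_s^\psi\varphi'=w\circ\Phi^{-1}\approx0$.
\end{proof}

\section{Wall Crossing and the Limit of the Averages}\label{wall-sec}

Call a tame signed measure $\mu$ {\it almost invariant} under a subset of some $V_\eta$ if $\mu(\varphi\circ v)\approx\mu(\varphi)$ for all slow $\varphi$ and all tame $v$ in the subset.

\begin{proposition}\label{crossing}
If $\mu$ is almost invariant under $V_\eta$ for one $\eta\in\mc E$, then it is so for all $\eta\in\mc E$.
\end{proposition}

\begin{proof}
Suppose that $\eta$ lies in a wall. Let $\chi(\eta)=0$, let $u\in\exp\mf g_\chi$ be tame, and put $\varphi'=\varphi\circ u-\varphi$ with $\varphi$ slow. By Lemma \ref{uniform}(i), there is $\kappa$ such that $\mu(\varphi'\circ v)\approx\mu(\varphi')$ for $v\in V_\eta$ with $\|v\|\le T^\kappa$. For small $\beta$, Proposition \ref{key} then gives
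\[ \mu(\varphi')\approx\mu\big(\mc A^{\psi_\eta}_{\beta\log T}\varphi'\big)\approx0. \]
So $\mu$ is almost invariant under $\exp\mf g_\chi$ whenever $\chi(\eta)\ge0$. If $\eta'$ is in either adjacent chamber, a tame element of $V_{\eta'}$ is a product of boundedly many tame elements of these sets. Hence $\mu$ is almost invariant under $V_{\eta'}$.

Conversely, the group of a chamber contains the group of each of its walls. Any two chambers are joined by a sequence of wall crossings, and the proposition follows.
\end{proof}

We need a version for functions, including some which oscillate quickly. Call a continuous function $F$ {\it $\beta$-slow} if it takes tame values at tame points, and $F(z)\approx F(z')$ whenever $z$ is tame and $d(z,z')\le T^{-\beta}$.

\begin{lemma}\label{dual}
Let $F$ be $\beta$-slow, with $F\circ v\approx F$ for all tame $v\in V_\eta$. Let $\tau$ be a signed measure of total mass zero on some $V_{\eta'}$, with tame support and tame total variation. If $w=\int F\circ v\,d\tau(v)$ is slow, then $w\approx0$.
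\end{lemma}

\begin{proof}
By \eqref{folner} and Proposition \ref{crossing}, test measures of type $(\eta,1)$ are almost invariant under all the groups, along every sequence $(\alpha_j,T_j)$. Lemma \ref{uniform}(ii) gives $\kappa$ such that $|m(\varphi\circ v)-m(\varphi)|\le T^{-\kappa}$ whenever $\|v\|$, $\sup|\varphi|$ and the Lipschitz constant of $\varphi$ are at most $T^\kappa$, and $m_0$ is supported in $Z(T^\kappa)$. Apply this with $T^\gamma$ in place of $T$, where $\gamma=(\beta+1)/\kappa$.

For tame $K$, a $\beta$-slow function $F_1$ differs negligibly on $Z(K)$ from
\[ z\mapsto\inf_{z'\in Z(K)}\big(F_1(z')+T^{\beta+1}d(z,z')\big). \]
This function is $T^{\beta+1}$-Lipschitz and can be truncated at $\sup_{Z(K)}|F_1|$. So every test measure $m$ of type $(\eta,\gamma)$ satisfies
\begin{equation}\label{fine}
m(F_1\circ v)\approx m(F_1)
\end{equation}
for all $\beta$-slow $F_1$ and all tame $v$ in any of the groups.

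Let $\mu=Fm$. For slow $\zeta$ and tame $v\in V_\eta$, \eqref{fine} gives $\mu(\zeta\circ v)\approx m((\zeta F)\circ v)\approx\mu(\zeta)$. By Proposition \ref{crossing}, $\mu$ is almost invariant under $V_{\eta'}$. For tame $v\in V_{\eta'}$, a second use of \eqref{fine} yields
\[ \int w\cdot(F\circ v)\,dm\approx\mu(w\circ v^{-1})\approx\mu(w). \]
Integrating against $\tau$ gives $\int w^2dm\approx0$, and Lemma \ref{detect} applies.
\end{proof}

We now average the function $f=\pi\circ\omega:Z\to\End(E)$. Its entries are slow, and $f(nz)=\pi(n)f(z)$ for $n\in N$. The conclusion concerns a single action $\alpha$, not a sequence.

\begin{theorem}\label{limit}
There is $\kappa>0$ such that, for every $\alpha$ in a $C^1$ neighborhood of $\alpha_\rho$, there is a continuous $f_\infty:Z\to\End(E)$ with the following properties.
\begin{enumerate}[(i)]
\item $f_\infty(nz)=\pi(n)f_\infty(z)$ for $n\in N$, and $f_\infty(vz)=f_\infty(z)$ for $v$ in any $V_\eta$.
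\item $\|\mc A_s^\psi f(z)-f_\infty(z)\|\le Ce^{-\kappa s}$ for every density $\psi$ on any $V_\eta$, provided $s\ge C$ and both $\|z\|$ and the size of $\psi$ are at most $e^{\kappa s}$.
\item For each $K$, $\sup_{Z(K)}\|f_\infty-f\|\to0$ as $\alpha\to\alpha_\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\eta\in\mc E$, and work first along a sequence, with $s=\log T$. By Lemma \ref{basic}(ii), $F=f\circ\Phi_{s\eta}$ is $\beta$-slow for large $\beta$. For tame $v\in V_{-\eta}$ the element $e^{s\eta}ve^{-s\eta}$ is negligible, so $F\circ v\approx F$. For tame densities $\psi,\psi'$ on $V_\eta$, the function
\[ \mc B_s^\psi f-\mc B_s^{\psi'}f=\int(\psi-\psi')(v)\,F\circ v\,dv \]
is slow by Lemma \ref{pushslow}. By Lemma \ref{dual} it is negligible, and so $\mc A_s^\psi f\approx\mc A_s^{\psi'}f$. Lemma \ref{uniform}(ii) turns this into
\[ \|\mc A_s^\psi f(z)-\mc A_s^{\psi'}f(z)\|\le e^{-\kappa s} \]
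for $\alpha$ in a neighborhood of $\alpha_\rho$, $s\ge C$, and data of size at most $e^{\kappa s}$.

For $0\le t\le1$ we have $\nu_{s+t}^{\psi_\eta}=\nu_s^\psi$ with $\psi$ of bounded size. Hence $\mc A_s^{\psi_\eta}f$ converges locally uniformly to a function $f_\infty$, and (ii) holds for this $\eta$. Replacing $z$ by $nz$ multiplies the average by $\pi(n)$ and conjugates the density by $n$. Replacing $z$ by $vz$, with $v\in V_\eta$, translates the density by $e^{-s\eta}ve^{s\eta}$. Thus $f_\infty$ is $N$-equivariant and $V_\eta$-invariant. For fixed $s$, Proposition \ref{action}(iv) shows that $\mc A_s^{\psi_\eta}f-f\to0$ uniformly on $Z(K)$ as $\alpha\to\alpha_\rho$. This gives (iii).

Return to a sequence. The function $f_\infty$ is slow. Indeed, given tame $z\approx z'$, take $s=\gamma\log T$ with $\gamma$ so small that Lemma \ref{basic}(iii) applies to the whole support of $\nu_s^{\psi_\eta}$. Then
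\[ f_\infty(z)\approx\mc A_s^{\psi_\eta}f(z)\approx\mc A_s^{\psi_\eta}f(z')\approx f_\infty(z'), \]
and these values are tame. Lemma \ref{dual}, with $F=f_\infty$ and $\tau=\delta_v-\delta_e$, now gives $f_\infty\circ v\approx f_\infty$ for tame $v$ in any $V_{\eta'}$. By Lemma \ref{uniform}(ii), for $\alpha$ in a smaller neighborhood and any given $v,z$, the difference $f_\infty(vz)-f_\infty(z)$ has norm at most $T^{-\kappa'}$ for all large $T$. So it vanishes, and (i) is proved.

Finally, let $\psi$ be a tame density on any $V_{\eta'}$ and let $z$ be tame. The measure $\mu=\int\delta_{vz}\,d\nu^\psi_{\log T}(v)$ is almost invariant under $V_{\eta'}$ by \eqref{folner}, and hence under $V_\eta$. For small $\beta$, Lemma \ref{uniform}(i) gives
\[ \mc A^\psi_{\log T}f(z)=\mu(f)\approx\mu\big(\mc A^{\psi_\eta}_{\beta\log T}f\big)\approx\mu(f_\infty)=f_\infty(z). \]
Lemma \ref{uniform}(ii) yields (ii) in general, after decreasing $\kappa$ and the neighborhood.
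\end{proof}

\section{Construction and Regularity of the Conjugacy}\label{conj-sec}

From now on $\alpha$ is a single smooth action, and constants $C_\alpha$ may depend on its higher derivatives. We prove:

\begin{theorem}\label{finite}
Let $\rho$ satisfy \condM\ and let $k\ge1$. Then the conclusion of Theorem \ref{main} holds with $h$ a $C^k$ diffeomorphism, for $\alpha$ in a $C^1$ neighborhood of $\alpha_\rho$ depending on $k$.
\end{theorem}

By equivariance, $\Theta(x)=f(x,g)^{-1}f_\infty(x,g)$ does not depend on $g$. It is a continuous function on $M$, uniformly close to $I$. Choose a small smooth disc $\mc S\subset\End(E)$ through $I$ such that $(n,S)\mapsto\pi(n)S$ is a local diffeomorphism of $N\times\mc S$ to $\End(E)$ at $(e,I)$. For each $x$ there is a unique $H(x)\in NH_0(x)$ near $e$ with
\begin{equation}\label{slice}
\pi(H(x))\,\Theta(x)\in\mc S.
\end{equation}
Put $h(x)=H(x)x$. This is a continuous map of $M$, which tends to the identity as $\alpha\to\alpha_\rho$. We use the same letter for its lift to $G$. Its graph $\Sigma\subset Z$ consists of the points with $\omega$ near $e$ and $f_\infty\in\mc S$. Hence $\Sigma$ is invariant under small elements of each $V_\eta$, and so under all of $V_\eta$.

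We need the following facts from normal hyperbolicity theory. See \cite[\S\S6--7]{hps} for the foliations, and \cite[Theorem B]{psw} and \cite{sag} for the holonomies.

\begin{theorem}\label{hps}
Let $\eta\in\mc E$, $L=L_\eta$, $a\in A$, $r\ge1$ and $\mu>1$. Suppose that $\Ad\rho(a)^{\pm1}$ have norm less than $\mu$ on $\Lie(L)$, and that $\Ad\rho(a)^{\mp1}$ has norm less than $\mu^{-r-2}$ on $\Lie(V_{\pm\eta})$. If the smooth diffeomorphism $\alpha^a$ is $C^1$-close enough to $\alpha_\rho^a$, then:
\begin{enumerate}[(i)]
\item It preserves a foliation $\mc W_\eta$ with uniformly $C^{r+1}$ leaves. The tangent bundle of $\mc W_\eta$ is close to $\Lie(L)$, and $\|D\alpha^{\pm a}\|\le\mu$ on it.
\item A homeomorphism $h_L$ close to the identity takes these leaves to $L^\circ$-orbits, and $h_L(\alpha^ax)$ lies in the local $L^\circ$-orbit of $\rho(a)h_L(x)$.
\item Points whose backward orbits stay close and approach each other at rate $O(\mu^{-2j})$ lie on the same local strong unstable manifold. Local strong unstable holonomies between leaves of $\mc W_\eta$ are uniformly $C^r$ diffeomorphisms.
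\end{enumerate}
\end{theorem}

Given $r$ and a small $\ve>0$, the hypotheses hold with $a=[t\eta]$ and $\mu=e^{\ve t}$ for large $t$, because $e^{-\ell(a)}\rho(a)$ grows polynomially in $t$. Lift to $G$. The maps $x\mapsto Lh_L(x)x^{-1}$ and $x\mapsto L\sigma(x)$ both take values near the base point of $L\backslash G$ and are equivariant for $B(a,\cdot)$. The uniqueness argument of Lemma \ref{section} shows that they coincide. Hence
\[ \mc L_g=\{x\in G:\Pi(x)\subset Lg\}=h_L^{-1}(Lg) \]
is a countable union of leaves of $\mc W_\eta$. Also $\mc L_g=h^{-1}(Lg)$.

For $x\in\mc L_g$ choose $l\in L$ with $(x,lg)\in\widetilde Z$. For $v\in V_\eta$, define a continuous map $\hol_v:\mc L_g\to\mc L_{vg}$ by
\begin{equation}\label{hol}
(lvl^{-1})(x,lg)=(\hol_v(x),\,lvg).
\end{equation}
By Proposition \ref{action}(i), this does not depend on the choice of $l$.

\begin{proposition}\label{leafwise}
Let $r\ge3$. If $\alpha$ is close enough to $\alpha_\rho$, then the maps $\hol_v$ are local $C^r$ diffeomorphisms, and $\Theta$ is uniformly $C^{r-1}$ along the leaves of every $\mc W_\eta$.
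\end{proposition}

\begin{proof}
Fix $(x_0,g)\in\widetilde Z$ with $gx_0^{-1}$ near $e$, and let $x$ range over a leaf disc of fixed small radius around $x_0$. We may take $l=l(x)$ continuous and bounded. Put $z=(x,lg)$, and let $v$ be in the support of $\nu_s^{\psi_\eta}$, so that $\|v\|\le Ce^{Cs}$.

Conjugate \eqref{hol} by $\Phi_{-j\ell(a)}$ and apply Proposition \ref{action}(ii) and Lemma \ref{growth}(i). From some time $j_0\le Cs/t+C_\ve$ on, the points $\alpha^{-ja}x$ and $\alpha^{-ja}\hol_v(x)$ are close and approach each other at rate $e^{-\theta\lambda tj/4}$. For small $\ve$ this is faster than $\mu^{-2j}$. So near each point,
\[ \hol_v=\alpha^{j_0a}\circ(\text{a local strong unstable holonomy})\circ\alpha^{-j_0a}. \]
The same reasoning applies to any $v\in V_\eta$, which proves the first assertion.

By the chain rule, the leafwise derivatives of $\alpha^{\pm j_0a}$ of order at most $r$ are bounded by $C_\alpha\mu^{C_rj_0}$. Those of $\hol_v$ are therefore bounded by $C_\alpha e^{C_r\ve s}$. Proposition \ref{action}(iii) also gives $\|vg\hol_v(x)^{-1}\|\le C_\ve e^{C\ve s}$. Hence
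\[ \Theta_s(x)=\pi(xg^{-1})\int\pi\big(vg\hol_v(x)^{-1}\big)\,d\nu_s^{\psi_\eta}(v) \]
has $C^r$ norm at most $C_\alpha e^{C_r\ve s}$ on the disc.

On the other hand $l$ commutes with $e^{s\eta}$. So \eqref{hol} gives $\Theta_s(x)=f(z)^{-1}\mc A_s^\psi f(z)$, where $\psi$ is $\psi_\eta$ conjugated by $l$. By Theorem \ref{limit}(ii), $\|\Theta_s-\Theta\|_{C^0}\le Ce^{-\kappa s}$. Interpolating,
\[ \|\Theta_{s+1}-\Theta_s\|_{C^{r-1}}\le C_\alpha\,e^{-\kappa s/r+C_r\ve s}. \]
The exponent $\kappa$ does not depend on $\ve$. Choosing $\ve<\kappa/(rC_r)$ makes the series converge, uniformly in $x_0$.
\end{proof}

\begin{lemma}\label{sard}
If $h$ is uniformly $C^2$ along $\mc W_\eta$, then its leafwise derivative is continuous on $M$ and maps $T\mc W_\eta$ isomorphically onto $\Lie(L_\eta)$ at every point.
\end{lemma}

\begin{proof}
Continuity follows from the Arzel\`a--Ascoli theorem. So the set $S\subset M$ of leafwise critical values is compact. Since $\Sigma$ is invariant, \eqref{hol} gives
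\[ h(\hol_v(x))=h(x)\,g^{-1}vg\qquad(x\in\mc L_g). \]
Thus $\hol_v$ takes critical points to critical points. Choosing $g=h(x)$ shows that $S$ is $V_\eta$-invariant. By Lemma \ref{minimal}, $S$ is empty or all of $M$. But $h^{-1}(Lg)=\mc L_g$ is a countable union of leaves of dimension $\dim L$, so by Sard's theorem almost every point of $Lg$ is a regular value. Hence $S$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Take an odd $r>k+\dim G+1$ in Proposition \ref{leafwise}.

First let $\eta$ lie in a chamber, so that $L_\eta=N$. On $\mc L_g$ we have $h(x)=n(x)g$ with $n(x)\in N$ determined by \eqref{slice}. The implicit function theorem shows that $h$ is uniformly $C^{r-1}$ along $\mc W_\eta$. By Lemma \ref{sard}, it is injective on leaf discs of a uniform size. Nearby points with the same image lie in one such disc, because their images under $h_N$ lie in the same local $N$-orbit. So $h$ is locally injective. By invariance of domain it is a covering map, and being homotopic to the identity it is a homeomorphism.

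Thus $p:\Sigma\to M$ is a $V_\eta$-equivariant homeomorphism. By Lemma \ref{minimal}, continuous $V_\eta$-invariant functions on $\Sigma$ are constant. We apply this twice.

Since $\Pi$ is $\alpha$-invariant, $h(\alpha^ax)=\iota(a,x)h(x)$ with $\iota(a,x)\in N$. Equivalently, $\alpha^a(x,h(x))\in\iota(a,x)^{-1}\Sigma$. The sets $n\Sigma$ partition $Z$ and are $V_\eta$-invariant, and $\alpha^a$ commutes with $V_\eta$. So $\iota(a,\cdot)$ is an invariant function on $\Sigma$, hence a constant $\iota(a)$. Then $\iota$ is a continuous homomorphism, $h$ conjugates $\alpha$ to $\alpha_\iota$, and $\iota\to\rho$ as $\alpha\to\alpha_\rho$.

Next, $f_\infty|_\Sigma=\pi(H)\Theta$ is constant. So $H$ is as regular as $\Theta$, and $h$ is uniformly $C^{r-1}$ along $\mc W_\eta$ for {\it every} $\eta\in\mc E$. By Lemma \ref{sard}, $h^{-1}$ is uniformly $C^{r-1}$ along the orbits of every $L_\eta$.

The algebras $\Lie(L_\eta)$ span $\mf g$, so we can choose a basis $X_i$ of $\mf g$ from their union. For $\varphi\in C^\infty(M)$, the elliptic operator $\sum X_i^{r-1}$ sends $\varphi\circ h^{-1}$ to a bounded function. Elliptic regularity and Sobolev embedding give $h^{-1}\in C^k$. The image of $Dh^{-1}$ contains every $T\mc W_\eta$. These spaces span $TM$, being close to the $\Lie(L_\eta)$. Hence $h$ is a $C^k$ diffeomorphism.
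\end{proof}

\section{A proof of Theorem \ref{main}}\label{proof-sec}

The neighborhood in Theorem \ref{finite} shrinks as $k$ grows. The following lemma removes this dependence.

\begin{lemma}\label{affine}
Let $\iota$ satisfy \condM. A $C^1$ diffeomorphism $\phi$ conjugating $\alpha_\iota$ to another translation action $\alpha_{\iota'}$ is $C^\infty$.
\end{lemma}

\begin{proof}
In the right-invariant frame, $D\phi$ is a continuous map $J:M\to GL(\mf g)$ with
\[ J(\iota(a)x)=\Ad\iota'(a)\,J(x)\,\Ad\iota(a)^{-1}. \]
Its entries span a finite-dimensional $\iota(A)$-invariant space of continuous functions. If $\varphi$ is in this space, the functions $\varphi_j=\varphi\circ\iota(a)^{-j}$ are therefore equicontinuous. Choose $a$ whose hyperbolic part lies in a chamber for $\iota$. For $v$ in the horospherical group contracted by $\iota(a)$,
\[ \varphi(vx)-\varphi(x)=\varphi_j(\iota(a)^jvx)-\varphi_j(\iota(a)^jx)\to0. \]
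By Lemma \ref{minimal}, $\varphi$ is constant. So $J$ is constant and $\phi(e^Yx)=e^{JY}\phi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Theorem \ref{finite} with $k=1$ gives a $C^1$ conjugacy $h$ from $\alpha$ to $\alpha_\iota$. As $\iota$ is close to $\rho$, it satisfies \condM. Let $k$ be arbitrary. If $h_1$ is a $C^\infty$ diffeomorphism sufficiently $C^1$-close to $h$, the smooth action $h_1\alpha h_1^{-1}$ lies in the neighborhood of $\alpha_\iota$ provided by Theorem \ref{finite} for $\iota$ and $k$. Some $C^k$ diffeomorphism $h_2$ then conjugates it to a translation action. By Lemma \ref{affine}, $h_2h_1h^{-1}$ is $C^\infty$. Hence $h$ is $C^k$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ is almost algebraic, with $\pi=\Ad$. Condition \condR\ says that each $\Lie(G^i)$ carries two non-proportional roots. Composed with $\ell$, the roots are the logarithms of the moduli of the joint eigenvalues of $\Ad\rho$. These vary continuously with $\rho$, so \condR\ is an open condition. It remains to check that it implies \condM.

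An almost regular $\eta$ has nonzero projection to every $\Lie(G^i)$. The quotient of a semisimple group with finite center and no compact factors by an irreducible lattice has a strong spectral gap: on functions of mean zero, no simple factor has almost invariant vectors \cite[Introduction]{kes}. This implies exponential decay of the matrix coefficients of smooth functions along every nontrivial $\R$-diagonalizable one-parameter subgroup \cite[\S2.4]{km}. So $e^{s\eta}$ is exponentially mixing on each $G^i/\Gamma^i$, hence on their product, and hence on $M$. Theorem \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Only necessity remains, and it follows from the usual time change argument. Suppose that \condR\ fails for $G^1$. Then $\rho(a)=e^{t(a)X}\rho'(a)$, where $X\in\Lie(G^1)$ is nonzero and $\R$-diagonalizable, $t:A\to\R$ is a homomorphism, and $\rho'$ takes values in the other factors. After an arbitrarily small change of $\rho$ we may assume $t\ne0$.

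Let $M_1$ be the quotient of $M$ by the other factors. The flow of $X$ on $M_1$ has a proper compact invariant subset, since there are compact flats \cite[\S8]{mos}. So it has two distinct ergodic measures $\mu_1,\mu_2$. Choose a smooth function $\tau$ on $M_1$, close to $1$, with $\int\tau^{-1}d\mu_1\ne\int\tau^{-1}d\mu_2$. Let $\phi_t$ be the flow of $\tau X$ on $M$, and put $\alpha^a=\phi_{t(a)}\circ\alpha_{\rho'}^a$. This action is as close to $\alpha_\rho$ as we like.

Fix $a$ with $t(a)\ne0$. Over $\mu_i$-typical points, the sum of the positive Lyapunov exponents of $\alpha^a$ equals $\Lambda_0+\Lambda_1(\int\tau^{-1}d\mu_i)^{-1}$, with $\Lambda_0$ and $\Lambda_1>0$ independent of $i$. For a $C^1$ conjugate of a translation, this sum is the same at all points. So $\alpha$ is not $C^1$ conjugate to a translation action.
\end{proof}

\section{Comments on the Remaining Cases}\label{comments-sec}

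Theorem \ref{general} is not limited to semisimple groups. It applies to a twisted example $G=S\ltimes V$, with $S$ semisimple and $V$ simply connected nilpotent, whenever $\dim\mf a\ge2$ and every nontrivial $\R$-diagonalizable one-parameter subgroup is exponentially mixing. This mixing property is given in \cite[\S2]{wkam} for the representations called excellent there. The argument does not distinguish the symplectic representations with a zero weight, which are excluded from the main theorem of \cite{vw}.

We have not proved $C^{\infty,1,\infty}$ rigidity in the following cases.

\begin{itemize}
\item Groups with compact factors, and twisted examples, for which \condM\ is not known.
\item Partially hyperbolic actions on double coset spaces $K\backslash G/\Gamma$, with $K$ compact.
\item Partially hyperbolic actions by automorphisms of tori and nilmanifolds. Lemma \ref{weighted} needs a continuous group of dilations of each root space. The suspension supplies one, but is not mixing.
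\end{itemize}

In the last two cases, rigidity under perturbations that are small in a high enough norm is proved in \cite{dk10,wkam}.

\end{document}
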